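# Uniruled six-manifolds contain no Sol Lagrangians: a short proof of the Mangolte–Welschinger theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mangolte and Welschinger proved that a Lagrangian hyperbolic torus bundle in a uniruled symplectic six-manifold bounds a symplectic disc of Maslov index zero with rationally nontrivial boundary. We give a short proof of a stronger statement, which they left open: no such Lagrangian exists. The proof stretches one neck, along a small perturbation of an explicit quartic hypersurface, and adds up Maslov indices.

## 1. Introduction

Following [MW, Definition 2.1], a closed connected symplectic manifold $(X,\omega)$ is *uniruled* if
$$\langle [pt]_k;[pt],\omega^k\rangle_A\neq0$$
for some $A\in H_2(X;\mathbb Z)$ and $k\ge2$. This is the genus zero Gromov–Witten invariant with $k+1$ marked points in fixed position and insertions $[pt],\omega,\dots,\omega$. A *hyperbolic torus bundle* is the suspension of a matrix in $GL_2(\mathbb Z)$ with real eigenvalues different from $\pm1$. It may be nonorientable.

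**Known results.** Viterbo and Eliashberg excluded negatively curved Lagrangians from uniruled manifolds of dimension at least six [EGH, Theorem 1.7.5]. Fukaya's work excludes orientable Sol Lagrangians from $\mathbb{CP}^3$ [F, Theorem 14.1]. For general $X$, the best result I know is the following, and I know of no proof other than the original one.

> **Theorem** [MW, Theorem 2.1]. Let $X$ be a closed uniruled symplectic six-manifold, and let $L\subset X$ be a Lagrangian submanifold homeomorphic to a hyperbolic torus bundle. Then there is a symplectic disc of Maslov index zero with boundary on $L$, whose boundary is nonzero in $H_1(L;\mathbb Q)$.

Mangolte and Winschinger's paper suggests that such $L$ might not exist at all, and explains why its method does not decide this [MW, §§2.1, 2.5].

**What is new.**

> **Theorem 1.** A closed uniruled symplectic six-manifold has no Lagrangian submanifold homeomorphic to a hyperbolic torus bundle.

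The hypotheses are the same, so Theorem 1 implies the theorem above in full, together with its corollaries in [MW]. Section 5, which is not needed for this, extends it to all closed Sol manifolds.

The proof has two parts.

1. An explicit neighbourhood of $L$ has only Reeb orbits of index $0$ or $1$, up to any prescribed action (§3).
2. After stretching the neck, a curve through a generic point of this neighbourhood needs four ends of index $1$. Capping each of them costs Maslov index at least $2$. The rational curves supplied by uniruledness cannot afford this (§4).

The proof in [MW] uses the integration of Sol geodesics by elliptic functions, estimates of elliptic integrals, and Morse–Bott moduli spaces. It then needs many nested necks with a pigeonhole argument, a classification of the limit buildings, and a degree argument in an infinite cyclic cover. None of these steps appears here, and no result of [MW] is used.

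**Credit for ideas.** The neck-stretching strategy is Eliashberg's. Counting the branches of a building after a nondegenerate perturbation follows Cieliebak and Mohnke [CM]. Making the neighbourhood thin in the torus directions is an idea of [MW]. The first integral $p_xp_y$ with which we do so is familiar from [BT]. The reduction to three-point invariants is as in [HLR].

## 2. Standard tools

Nothing in this section is specific to Sol.

### Conley–Zehnder indices

We use $\lambda=p\,dq$, the symplectic form $dp\wedge dq$, and Hamilton's equations $\dot q=\partial_pH$, $\dot p=-\partial_qH$. A positive definite Hamiltonian thus rotates the $(p,q)$-plane counterclockwise. A counterclockwise half-turn of a line has Maslov index $1$.

The index $\mathrm{CZ}$ of a nondegenerate symplectic path is homotopy invariant and additive under direct sums. It has the following properties; see [G] and [Lo].

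* **(C1)** If the flow of a nondegenerate quadratic Hamiltonian $Q$ has no nonconstant orbit of period at most $T$, its index on $[0,T]$ is half the signature of $Q$.
* **(C2)** For a path in $Sp(2)$ with hyperbolic endpoint, $\mathrm{CZ}$ is the Maslov index of the loop traced by an eigenline of the endpoint.
* **(C3)** For a path in $Sp(4)$ with endpoint $\Phi$, we have $(-1)^{\mathrm{CZ}}=\operatorname{sign}\det(I-\Phi)$.
* **(C4)** If the endpoint of a path has a fixed space of dimension $\nu$, the indices of any two sufficiently nearby nondegenerate paths differ by at most $\nu$.

Let $L$ be a closed three-manifold. Let $W\subset T^*L$ be a compact *star-shaped* domain, meaning a neighbourhood of the zero section whose boundary $\Sigma$ is transverse to the fibrewise radial vector field. Then $\lambda|_\Sigma$ is a contact form, with contact structure $\xi$. Closed Reeb orbits may be multiply covered, and the *action* of an orbit $\gamma$ is $\int_\gamma\lambda$.

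Let $V$ be the Lagrangian distribution tangent to the cotangent fibres. Given a symplectic trivialization $\tau$ of $\xi$ along a nondegenerate closed orbit $\gamma$, let $\ell^\tau(\gamma)$ be the Maslov index of the loop of Lagrangian planes $V\cap\xi$. It is even exactly when the projection of $\gamma$ preserves the orientation of $L$. The integer
$$m(\gamma)=\mathrm{CZ}^\tau(\gamma)-\ell^\tau(\gamma)$$
does not depend on $\tau$.

### Holomorphic curves

Suppose that $W$ is symplectically embedded in a closed six-manifold $X$, and that all closed Reeb orbits on $\Sigma$ are nondegenerate. Stretching the neck splits $X$ into three pieces: the *bottom* $T^*L$, the *middle* $\mathbb R\times\Sigma$, and the *top*, which is the completion of $X\setminus\operatorname{int}W$. We use a compatible almost complex structure $J$ that is cylindrical on the neck.

A *curve* is a nonconstant finite energy $J$-holomorphic sphere in one of these pieces, with finitely many punctures, possibly none. Its positive and negative *ends* are asymptotic to closed Reeb orbits. Bottom curves have no negative ends, and top curves have no positive ends.

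* **(H1) Factorization** [N, §3.2]. Every curve $u$ is a branched cover of a simple curve $v$. The ends of $u$ map onto the ends of $v$, preserving signs. The orbit at an end of $u$ covers the orbit at its image.

* **(H2) Transversality** [D], [W, Lectures 7–8]. For generic $J$, the simple curves in each piece form a countable union of manifolds. Since $\dim X=6$, the dimension at $v$ is
$$\operatorname{ind}v=2c_1^\tau(v)+\sum\nolimits_+\mathrm{CZ}^\tau-\sum\nolimits_-\mathrm{CZ}^\tau ,$$
where the sums run over the positive and negative ends. In particular $\operatorname{ind}v\ge0$. A marked point adds two dimensions, so by Sard's theorem almost every point lies on no simple curve of index less than $4$.

* **(H3) Compactness** [BEHWZ, §10]. A sequence of genus zero stable maps in a class $B$, with neck length tending to infinity, has a subsequence converging to a *building*. This consists of curves and constant spheres arranged in a bottom level, some middle levels and a top level. The positive ends of each level are matched with the negative ends of the next, at equal orbits. With matched ends and nodes as edges, the components form a tree, and they glue to a cycle in class $B$. If all the maps pass through a fixed point outside the neck, so does some curve of the building.

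For a curve $u$, put
$$\mu(u)=2c_1^\tau(u)+\sum\nolimits_+\ell^\tau-\sum\nolimits_-\ell^\tau ,$$
so that
$$\operatorname{ind}u=\mu(u)+\sum\nolimits_+m-\sum\nolimits_-m. \tag{1}$$
The number $\mu(u)$ is the Maslov index of the pulled-back tangent bundle with boundary condition $V$ [MS, Appendix C.3]. Hence:

* **(M1)** $\mu(u)=0$ for bottom and middle curves, because $V$ extends over the whole curve.
* **(M2)** $\mu(u)=d\,\mu(v)$ if $u$ is a $d$-fold cover of $v$.
* **(M3)** Modulo $2$, $\mu(u)$ is the number of ends that project to orientation-reversing loops in $L$.
* **(M4)** The sum of $\mu$ over a building in class $B$ is $2c_1(B)$, because the terms $\ell^\tau$ cancel in pairs.

## 3. A neighbourhood whose orbits have index 0 or 1

Let $L$ be homeomorphic to a hyperbolic torus bundle. By Moise's theorem it is diffeomorphic to that bundle. In eigencoordinates for the monodromy, $L=\Gamma\backslash\mathbb R^3$, where every element of $\Gamma$ has the form
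$$(x,y,z)\longmapsto(\pm e^{s}x+x_0,\ \pm e^{-s}y+y_0,\ z+s). \tag{2}$$
On $T^*\mathbb R^3$ put
$$a=e^zp_x,\qquad b=e^{-z}p_y,\qquad c=p_z .$$
All maps (2) preserve $a^2$, $b^2$ and $c$, so these functions descend to $T^*L$. Let $D=\{a^2+b^2+c^2<2\}\subset T^*L$.

**Proposition 2.** *For every $E>0$ there is a star-shaped domain $W\subset D$ with nondegenerate Reeb flow, such that every closed orbit $\gamma$ of action at most $E$ satisfies:*

* (i) $m(\gamma)\in\{0,1\}$;
* (ii) *if $\gamma$ covers $\gamma'$, then $m(\gamma)=m(\gamma')$;*
* (iii) *if $m(\gamma)=1$, then $\gamma$ projects to an orientation-preserving loop in $L$.*

**Proof.** Set $N=(Ee^E)^4$ and
$$F=\tfrac12\left(a^2+b^2+c^2+Na^2b^2\right),\qquad \Sigma_0=\{F=\tfrac12\}\subset D .$$
On $\Sigma_0$ the radial derivative of $F$ is $\lambda(X_F)=1+Na^2b^2\ge1$. So $\Sigma_0$ bounds a star-shaped domain, and a closed Reeb orbit of action at most $E$ is an orbit of $X_F$ of period $T\le E$. We compute linearized flows on $T\Sigma_0/\mathbb RX_F\cong\xi$, where the time parametrization does not affect the index.

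**Step 1: the closed orbits.** The momenta $p_x,p_y$ are conserved, and $ab=p_xp_y$ does not involve $z$. Hence
$$\dot z=c,\qquad \dot a=ca,\qquad \dot b=-cb,\qquad \dot c=b^2-a^2,\qquad \ddot c=-2(a^2+b^2)c .$$
Consider a closed orbit of period $T\le E$. At a maximum of $c$ we have $a^2=b^2$. Since $Na^2b^2\le1$, this gives $|a|=|b|\le N^{-1/4}$ there.

If this common value is zero, then $a\equiv b\equiv0$ and $c\equiv\pm1$. We call the orbit *vertical*.

Otherwise $\log|a|$ is periodic, so $\int_0^Tc\,dt=0$. Since $|c|\le1$, we have $|a|,|b|\le e^EN^{-1/4}=1/E$ along the whole orbit. Integration by parts and Wirtinger's inequality give
$$\int_0^T\dot c^2=2\int_0^T(a^2+b^2)c^2\le\frac4{E^2}\Big(\frac T{2\pi}\Big)^2\int_0^T\dot c^2\le\frac1{\pi^2}\int_0^T\dot c^2 .$$
Thus $c\equiv0$ and $|a|\equiv|b|\equiv r$, with $0<r\le1/E$. We call the orbit *horizontal*.

**Step 2: vertical orbits.** Here $\xi$ is the sum of the $(p_x,x)$-plane and the $(p_y,y)$-plane. The linearized flow is generated by $\frac12(e^{2z}p_x^2+e^{-2z}p_y^2)$. It preserves both planes and fixes $\partial_x$ and $\partial_y$.

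The deck transformation closing the orbit has $s=\pm T\ne0$. It preserves both planes and multiplies $\partial_x,\partial_y$ by $\pm e^{s},\pm e^{-s}$. So the return map is hyperbolic on each plane, with eigenlines $\mathbb R\partial_x$ and $\mathbb R\partial_y$.

In each plane the eigenline is everywhere transverse to the line cut out by $V$, so these two loops of lines have the same Maslov index. By (C2), $m=0$.

**Step 3: horizontal orbits.** Lift the orbit to $T^*\mathbb R^3$ and apply a map (2) to arrange $z=0$ and $p_x=p_y=r$. The orbit moves in the direction $\partial_x+\partial_y$. The deck transformation closing it preserves $z,p_x,p_y$, so it is a translation. In particular it preserves orientation.

Along the orbit, $T\Sigma_0=\{\delta p_x+\delta p_y=0\}$. On $T\Sigma_0/\mathbb RX_F$ use the coordinates
$$C=\delta p_z,\qquad P=\delta p_x,\qquad Z=\delta z+P/r,\qquad U=\delta x-\delta y+C/r .$$
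The symplectic form is $dC\wedge dZ+dP\wedge dU$. In this trivialization $V\cap\xi$ is constant, so $\ell=0$.

The linearized flow is generated by the quadratic Taylor term $Q$ of $F$. To find it, write
$$F=\tfrac12c^2+\tfrac12(a-b)^2+ab+\tfrac N2(ab)^2$$
and substitute $p_x=r+P$, $p_y=r-P$. Then $ab=r^2-P^2$, and $a-b=2rZ$ to first order. Therefore
$$Q=\left(\tfrac12C^2+2r^2Z^2\right)-(1+Nr^2)P^2. \tag{3}$$
The flow is the sum of a positive rotation through the angle $2rT\le2<\pi$ and a nontrivial shear. The return map has eigenvalues $e^{\pm2irT},1,1$, and its fixed space is one-dimensional.

For small $\varepsilon>0$, the forms $Q+\varepsilon U^2$ and $Q-\varepsilon U^2$ have signatures $2$ and $0$. By (C1) their flows have indices $1$ and $0$. By (C4), every sufficiently nearby nondegenerate path therefore has index $0$ or $1$.

**Step 4: perturbation.** Nondegenerate contact forms are $C^\infty$-dense among those defining $\xi$. Choose $W\subset D$ so that $\partial W$ is a sufficiently small nondegenerate radial perturbation of $\Sigma_0$. By Arzelà–Ascoli, each closed orbit of action at most $E$ is then close, together with its linearized flow, to one of the orbits in Step 1. The two types are distinguished by whether $s\ne0$ in the closing deck transformation, so an orbit and its covers have the same type.

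Orbits of vertical type have $m=0$. Orbits of horizontal type preserve orientation and have $m\in\{0,1\}$. This proves (i), (iii), and the vertical case of (ii).

Finally, let $\gamma$ be the $d$-fold cover of an orbit $\gamma'$ of horizontal type. By Step 3, the return map $\Phi$ of $\gamma'$ has no negative real eigenvalue. Its nonreal eigenvalues come in conjugate pairs, so
$$\frac{\det(I-\Phi^d)}{\det(I-\Phi)}=\prod_{\rho\in\operatorname{spec}\Phi}(1+\rho+\dots+\rho^{d-1})>0 .$$
By (C3), $m(\gamma)\equiv m(\gamma')\pmod 2$. Both lie in $\{0,1\}$, so they are equal. ∎

## 4. Proof of Theorem 1

Suppose that $L$ is Lagrangian in a uniruled six-manifold $X$. By Weinstein's neighbourhood theorem, after multiplying $\omega$ by a large constant we may assume that $D$ embeds symplectically in $X$.

**Step 1: a class with $c_1\le4$.** For $k\ge3$, the splitting axiom ([RT], [MS, §11.1]) gives
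$$\langle [pt]_k;[pt],\omega^k\rangle_A=\sum_{B+B'=A}\ \sum_i\ \langle [pt],\omega,e_i\rangle_B\ \langle [pt]_{k-1};e^i,\omega^{k-1}\rangle_{B'},$$
where $(e_i)$ and $(e^i)$ are dual homogeneous bases of $H^*(X;\mathbb R)$. So $\langle [pt],\omega,e\rangle_B\ne0$ for some $B$ and some homogeneous class $e$. For $k=2$ this is the hypothesis itself.

We have $B\ne0$ because $[pt]\cup\omega=0$. The dimension formula reads $6+2c_1(B)=6+2+\deg e$. Thus $c_1(B)\le4$, with equality only if $e$ is a multiple of $[pt]$. By Gromov compactness:

> For every compatible almost complex structure, there is a genus zero stable map in class $B$ through any given point. If $c_1(B)=4$, there is one through any two given points.

**Step 2: stretching the neck.** Take $W$ from Proposition 2 with $E=\omega(B)>0$, and take $J$ generic. By (H2), we can choose points $w\in W$ and $w'\in X\setminus W$, outside the neck, that lie on no simple curve of index less than $4$. Step 1 and (H3) give a building in class $B$ through $w$. If $c_1(B)=4$, we take it to pass through $w'$ too.

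Collapse the cylindrical directions to view the building as a cycle in $X$. Each curve then has nonnegative $\omega$-area. By Stokes' theorem, the total action of the orbits between two consecutive levels equals the area of the levels below them, which is at most $\omega(B)=E$. So Proposition 2 applies to every orbit of the building.

**Step 3: the individual curves.** Call an end *odd* if its orbit has $m=1$, and let $n_\pm$ count the odd positive and negative ends of a curve. Let $u$ be a curve of the building and $v$ its underlying simple curve. By (1) and (i),
$$0\le\operatorname{ind}v=\mu(v)+n_+(v)-n_-(v).$$
By (ii), an end of $u$ is odd exactly when its image in $v$ is odd. With (M1) and (M2), this gives three facts.

* **(a)** A bottom curve $u$ through $w$ has at least four odd ends. Indeed, $n_+(u)\ge n_+(v)=\operatorname{ind}v\ge4$.
* **(b)** A middle curve with an odd negative end has an odd positive end. Indeed, $n_+(v)\ge n_-(v)$.
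* **(c)** A top curve has $\mu(u)\ge\mu(v)=\operatorname{ind}v+n_-(v)\ge0$. In particular, $\mu(u)\ge1$ if it has an odd end, and $\mu(u)\ge4$ if it passes through $w'$.

By (M1) and (c), every component of the building has $\mu\ge0$.

**Step 4: the count.** Remove from the tree a bottom curve through $w$. By (a), four of the resulting branches were attached to it at odd ends. They are distinct because the building is a tree.

We claim that each of these four branches has total Maslov index at least $2$. Start at the attaching end and use (b) to follow odd ends upwards, level by level. We reach a top curve of the branch that has an odd end, so the total is positive by (c). The total is also even by (M3): the orbits inside the branch are counted twice, and the attaching orbit preserves orientation by (iii). This proves the claim.

By (M4), $2c_1(B)\ge4\cdot2$. Hence $c_1(B)=4$, and some top curve passes through $w'$. At least three of the four branches do not contain that curve, so
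$$8=2c_1(B)\ \ge\ 3\cdot2+4=10 .$$
This contradiction proves Theorem 1, and with it [MW, Theorem 2.1]. ∎

## 5. Two complements

Neither is needed for the proof above.

### A check on the sign in (3)

In [MW, Proposition 1.3 and Lemma 2.1], a horizontal geodesic contributes $2$ to the index of a bottom curve. Here a horizontal orbit contributes at most $1$. The discrepancy comes from the shear, whose sign in (3) is opposite to that of the rotation. Since this sign is essential, we check it independently.

For $N=0$, our flow is the geodesic flow of the Sol metric $e^{-2z}dx^2+e^{2z}dy^2+dz^2$. For geodesic flows, $m$ is the Morse index [V]. Vary a horizontal geodesic of length $T$ by
$$x=(t+\eta)/\sqrt2,\qquad y=(t-\eta)/\sqrt2,\qquad z=\bar z+\zeta,$$
with $\eta,\zeta$ periodic, $\zeta$ of mean zero, and $\bar z$ constant. The quadratic term of the integral of the squared speed is
$$\int_0^T\left[(\dot\eta-2\zeta)^2+(\dot\zeta^2-2\zeta^2)+2\bar z^2\right]dt .$$
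For $T<\sqrt2\,\pi$, Wirtinger's inequality shows that this form has index $0$ and nullity $1$. Nearby nondegenerate geodesics therefore have index $0$ or $1$, in agreement with §3.

### All closed Sol manifolds

**Theorem 3.** *No closed Sol manifold is a Lagrangian submanifold of a closed uniruled symplectic six-manifold.*

**Proof.** It suffices to extend Proposition 2. The isometries of Sol are the maps (2) and their compositions with $\sigma(x,y,z)=(y,x,-z)$ [S, §4]. They all preserve $F$ and $D$. Call a closed orbit a *flip* if its closing deck transformation is not of the form (2). Section 3 applies unchanged to orbits that do not cover a flip. We will arrange that every cover of a flip, of action at most $E$, has $m=0$.

Define $N$ using $2E$ in place of $E$. The double of a flip of action at most $E$ has $s=0$, so it is horizontal. Normalize it as in Step 3 of §3. The flip is then closed by $\sigma$ followed by a translation, which acts as $-I$ on $(C,Z,P,U)$. Its return map has eigenvalues $-e^{\pm2irT},-1,-1$. So these flips are nondegenerate, and hence finite in number.

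Replace $F$ by $F-\varepsilon g$, where $g$ and $dg$ vanish along these flips and the quadratic term of $g$ on $\xi$ is $U^2$. For small $\varepsilon>0$ the flips of action at most $E$ are unchanged, and along them $Q$ becomes $Q-\varepsilon U^2$. Consider their covers of action at most $E$.

* An even cover is nondegenerate and has $m=0$, by (C1).
* For an odd cover, scale the quadratic Hamiltonian down to zero. The return map stays nondegenerate, because all rotation angles remain below $\pi$ in absolute value. At the end, a trivialization turning each coordinate plane through $\pi$ gives $\mathrm{CZ}=\ell=2$. So again $m=0$.

These indices survive the perturbation in Step 4 of §3. Thus Proposition 2 holds, and §4 applies unchanged. ∎

Smooth projective uniruled varieties are uniruled in the sense used here [K, Theorem 4.2.10], and their real loci are Lagrangian. Hence no component of the real locus of a smooth uniruled real projective threefold is a Sol manifold, as Kollár expected.

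## References

[BEHWZ] F. Bourgeois, Y. Eliashberg, H. Hofer, K. Wysocki, E. Zehnder, *Compactness results in symplectic field theory*, Geom. Topol. 7 (2003), 799–888.

[BT] A. Bolsinov, I. Taimanov, *Integrable geodesic flows with positive topological entropy*, Invent. Math. 140 (2000).

[CM] K. Cieliebak, K. Mohnke, *Punctured holomorphic curves and Lagrangian embeddings*, Invent. Math. 212 (2018); arXiv:1411.1870.

[D] D. Dragnev, *Fredholm theory and transversality for noncompact pseudoholomorphic maps in symplectizations*, Comm. Pure Appl. Math. 57 (2004).

[EGH] Y. Eliashberg, A. Givental, H. Hofer, *Introduction to symplectic field theory*, Geom. Funct. Anal., Special Volume, Part II (2000), 560–673.

[F] K. Fukaya, *Application of Floer homology of Lagrangian submanifolds to symplectic topology*, NATO Sci. Ser. II 217, Springer, 2006, 231–276.

[G] J. Gutt, *Generalized Conley–Zehnder index*, arXiv:1307.7239.

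[HLR] J. Hu, T.-J. Li, Y. Ruan, *Birational cobordism invariance of uniruled symplectic manifolds*, Invent. Math. 172 (2008), 231–275.

[K] J. Kollár, *Low degree polynomial equations: arithmetic, geometry and topology*, Progr. Math. 168, Birkhäuser, 1998, 255–288.

[Lo] Y. Long, *Index Theory for Symplectic Paths with Applications*, Progr. Math. 207, Birkhäuser, 2002.

[MS] D. McDuff, D. Salamon, *J-holomorphic Curves and Symplectic Topology*, 2nd ed., AMS, 2012.

[MW] F. Mangolte, J.-Y. Welschinger, *Do uniruled six-manifolds contain Sol Lagrangian submanifolds?*, Int. Math. Res. Not. (2012). Numbering follows arXiv:1001.2927.

[N] J. Nelson, *Automatic transversality in contact homology I: Regularity*, Abh. Math. Semin. Univ. Hambg. 85 (2015); arXiv:1407.3993.

[RT] Y. Ruan, G. Tian, *A mathematical theory of quantum cohomology*, J. Differential Geom. 42 (1995).

[S] P. Scott, *The geometries of 3-manifolds*, Bull. London Math. Soc. 15 (1983), 401–487.

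[V] C. Viterbo, *A new obstruction to embedding Lagrangian tori*, Invent. Math. 100 (1990), 301–320.

[W] C. Wendl, *Lectures on Symplectic Field Theory*, arXiv:1612.01009.
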